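\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{_\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\HS}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathfrak h}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ii}{\mathrm i}
\newcommand{\loc}{_{\rm loc}}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{Im}

\title{The $\delta'$-gas as a limit of $N$ particles in a thin waveguide}
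\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ identical particles in a straight waveguide of width $\eps$, interacting through a pair potential of range $\eps$ and size $\eps^{-2}$. The profile of the potential is an arbitrary bounded even function of finite range. It may bind molecules of any size, and nothing is assumed about the spectra of three or more particles. We prove that for every $N$ the limit $\eps\to0$ is a solvable model determined by the two-body problem. Near a two-body threshold resonance, spinless fermions converge to the Cheon--Shigehara gas with $\delta'$-interactions, bosons to the Lieb--Liniger gas, and particles with spin to the Gaudin--Yang model. Resolvents and unitary groups converge strongly, in mean square with respect to the detuning from the resonance. Off resonance the particles become impenetrable. For trapped spinless particles satisfying a stability condition we obtain norm resolvent convergence and convergence of eigenvalues, with no averaging.
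\end{abstract}

\section{Introduction}

This paper deals with the derivation of one-dimensional solvable many-body models from Schr\"odinger operators with ordinary pair forces in a thin waveguide. We first recall the models.

There are two basic point interactions on the line \cite{AGHH}. For the $\delta$-interaction the wave function is continuous and its derivative jumps. The $\delta'$-interaction of strength $\beta\in\R\cup\{\infty\}$ is given by
\begin{equation}\label{dprime}
\psi'(-0)=\psi'(+0),\qquad \psi(+0)-\psi(-0)=\beta\psi'(\pm0).
\end{equation}
Both remain solvable when they act \emph{between} particles. The operator
\begin{equation}\label{LL}
-\Delta+\alpha\sum_{i<j}\delta(z_j-z_i)\quad\text{in }L^2(\R^N)
\end{equation}
was diagonalized by Lieb and Liniger \cite{LL} for bosons, and by Gaudin \cite{Ga} and Yang \cite{Ya} for fermions with spin. Spinless fermions do not feel the $\delta$-interaction. Their contact interaction is \eqref{dprime}, imposed in each variable $z_j-z_i$. Cheon and Shigehara \cite{CS} observed that multiplication by $\prod_{i<j}\sign(z_j-z_i)$ turns this \emph{$\delta'$-gas} into the Lieb--Liniger gas with $\alpha=8/\beta$.

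For one particle, and hence for the relative motion of two, approximations of point interactions are well understood. Cardone and Khrabustovskyi \cite{CK} obtained \eqref{dprime} with $\beta\ge0$ from a thin Neumann waveguide with a small window. Another mechanism is to detune a zero-energy resonance by an amount of order $\eps$. It was used by \v Seba \cite{Se} on the half-line and by Cacciapuoti and Exner \cite{CE} in a bent waveguide. For atoms in a tight guide, the two-body computations are due to Olshanii \cite{Ol} for bosons and to Granger and Blume \cite{GB} for fermions. On their basis, spin-polarized fermions near an odd-wave resonance are commonly described by the $\delta'$-gas \cite{GO}.

Rigorous results for $N\ge3$ concern the $\delta$-interaction. Seiringer and Yin \cite{SY} derived \eqref{LL} with $\alpha\ge0$ from a three-dimensional gas with a non-negative potential whose range is much smaller than the width. On the line, \eqref{LL} is the norm resolvent limit for potentials $\eps^{-1}v(z/\eps)$; see \cite{BCFT} for three particles and \cite{GHL} for $N$ bosons. For the $\delta'$-gas, Granet, Bertini and Essler \cite{GBE,Gr} proposed a particular one-dimensional potential and used it in many-body perturbation theory. We know of no earlier proof of operator convergence to the $\delta'$-gas with $N\ge3$.

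The two-body computation does not obviously determine the many-body limit, for three reasons.
\begin{itemize}
\item Collisions of three and of four particles have codimension two and three. They can therefore carry point interactions of their own, and pair potentials of size $\eps^{-2}$ are large enough to act on these sets. Three-body couplings are indeed studied in this context \cite{Ni,SN}.
\item A potential with an odd resonance must have an attractive part. It may bind clusters with energies of order $-\eps^{-2}$, and then there is no uniform lower bound for the quadratic forms.
\item Three slow particles can recombine into a fast dimer and a fast atom \cite{MEG,Ch}. The limiting dynamics could thus fail to be unitary.
\end{itemize}

We now outline our results. In the waveguide $\Omega\e=\eps S\times\R$ we put $N$ particles with the pair potential
\[
\eps^{-2}(V+\eps\mu W)(x/\eps),
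\]
and we subtract the transversal ground state energy. Here $V$ is any bounded even function of finite range, $W\ge0$, and $\mu\in\R$ is the \emph{detuning}. If $V$ has a two-body resonance at the threshold, then for every $N$ the limit is \eqref{LL} with $\alpha=\sqrt2\,\gamma\mu$, or its fermionic version. The constant $\gamma>0$ is computed from the resonance function. Convergence holds in the strong resolvent sense, in mean square with respect to $\mu$ (Theorem~\ref{th1}). Without a resonance the limit has Dirichlet conditions on the collision planes (Theorem~\ref{th2}). Under a stability condition we get norm resolvent convergence for individual $\mu$ (Theorem~\ref{th3}).

The proof has two main ingredients. First, we make $\mu$ complex, as in spectral averaging \cite{SW,CH}. This bounds the probability of close pairs, and the bound rules out singularities in codimension three. It does not rule out logarithmic singularities at triple collisions. For these we construct a zero-energy three-body solution, in the presence of open and threshold dimer channels, whose fast part is negligible compared with its slow part (Proposition~\ref{three}).

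\subsection*{Applications}

Take an attractive well of any shape, for instance a rotation invariant one in $\R^3$. By adjusting its depth alone one obtains the $\delta'$-gas of any strength $\beta\ne0$, for all $N$ simultaneously (Corollary~\ref{cor}). This includes negative $\beta$, and $\beta=\infty$, the fermionic Tonks--Girardeau gas of \cite{GO}.

Since the unitary groups converge, the probability of forming tightly bound molecules during a fixed macroscopic time tends to zero. In particular, Theorem~\ref{th2} proves the metastability, on this time scale, of the gas-like states of strongly attractive confined bosons discussed in \cite{ABGG}.

\smallskip
Section~\ref{sec2} contains the precise statements. In Section~\ref{sec3} we construct zero-energy solutions for two and three particles. They serve as test functions in Section~\ref{sec4}, where the theorems are proved.

\section{Setting of the problem and the main results}\label{sec2}

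We write $x=(\tilde x,z)\in\R^{n-1}\times\R$. The cross-section $S$ and the transversal operator $T$ in $L^2(S)$ are one of the following:
\begin{itemize}
\item $S$ is a bounded Lipschitz domain, and $T$ is its Neumann or Dirichlet Laplacian minus the lowest eigenvalue;
\item $S=\R^{n-1}$ and $T=-\Delta+|\tilde x|^2-(n-1)$;
\item $n=1$, $S$ is a point and $T=0$.
\end{itemize}
Thus $T\ge0$ has compact resolvent, and its kernel is spanned by a normalized function $\chi>0$.

Let $V,W\in L^\infty(\R^n)$ be real and even, and let them vanish for $|z|\ge r_0$. We assume that $W\ge0$ and that $W$ is bounded below by a positive constant near the origin. We also allow a measurable external potential $U_0$ with $0\le U_0(z)\le C(1+|z|)^p$.

From now on $z=(z_1,\dots,z_N)$ and $U(z)=\sum_jU_0(z_j)$. After stretching the transversal variables by $\eps^{-1}$, the Hamiltonian acts in $L^2(\R^N\times S^N)$ as
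\[
\A\e^\mu=L\e+\mu W\e+U,
\]
where
\begin{gather*}
L\e=-\Delta_z+\frac1{\eps^2}\sum_jT_j+\frac1{\eps^2}\sum_{i<j}V\Big(\tilde x_j-\tilde x_i,\frac{z_j-z_i}\eps\Big),\\
W\e=\frac1\eps\sum_{i<j}W\Big(\tilde x_j-\tilde x_i,\frac{z_j-z_i}\eps\Big).
\end{gather*}
We regard wave functions as vector-valued functions of the longitudinal variables. Gradients, supports and the word ``local'' refer to these variables. Solutions of equations are always assumed to lie locally in the operator domain.

For $\sigma\in\{+,-\}$, a function is \emph{$\sigma$-symmetric} if exchanging two particles multiplies it by $\sigma$. The relative motion of two particles is governed by
\[
h=-\partial_r^2+T_1+T_2+V(\tilde x_2-\tilde x_1,\sqrt2\,r),\qquad r=(z_2-z_1)/\sqrt2.
\]
In this context $W$ means $W(\tilde x_2-\tilde x_1,\sqrt2\,r)$. Put $\iota_+=\chi\otimes\chi$ and $\iota_-=(\sign r)\,\chi\otimes\chi$. We call the \emph{channel $\sigma$ resonant} if there is a $\sigma$-symmetric function $\phi$ with
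\begin{equation}\label{res}
h\phi=0,\qquad \phi-\iota_\sigma\in L^2(\R\times S^2).
\end{equation}
Zero may also be an eigenvalue of $h$, so the solutions of \eqref{res} form an affine space. It has finite dimension by Lemma~\ref{two}. We set
\begin{equation}\label{gamma}
\gamma=\min_\phi\,(W\phi,\phi).
\end{equation}
We shall use the classical unique continuation theorem: a solution of a Schr\"odinger equation with a locally bounded potential on a connected open set is zero if it vanishes on a non-empty open subset. It gives $\gamma>0$.

Next we define the limiting operators. Let $\Gamma=\bigcup_{i<j}\{z_i=z_j\}\subset\R^N$, with surface measure $\delta_\Gamma$. Let $\A^\mu$ be the operator in $L^2(\R^N)$ associated with the form
\[
\int_{\R^N}\big(|\nabla u|^2+U|u|^2\big)\d z+\mu\gamma\int_\Gamma|u|^2\d\delta_\Gamma,\qquad u\in H^1(\R^N),\ U^{1/2}u\in L^2(\R^N).
\]
This is \eqref{LL} plus $U$, with $\alpha=\sqrt2\,\gamma\mu$. The operator $\A^\infty$ is associated with the first integral, restricted to functions vanishing on $\Gamma$. The spaces are identified by the isometry
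\[
Ju=u\,\chi^{\otimes N}\quad(\sigma=+),\qquad Ju=\prod_{i<j}\sign(z_j-z_i)\;u\,\chi^{\otimes N}\quad(\sigma=-).
\]

We fix $\sigma$ and treat two situations.
\begin{enumerate}
\item[(I)] \emph{Spinless bosons or fermions.} The operator $\A\e^\mu$ is restricted to $\sigma$-symmetric functions, and $\A^\mu$ to the space $\HS$ of symmetric functions in $L^2(\R^N)$. For $\sigma=-$, the sign factor in $J$ turns $\A^\mu$ into the $\delta'$-gas with
\[
\beta=4\sqrt2\,(\gamma\mu)^{-1}.
\]
\item[(II)] \emph{No symmetry restriction.} Here $\HS=L^2(\R^N)$, and we assume that the channel $-\sigma$ is not resonant. For $\sigma=+$ the map $J$ commutes with permutations, so this covers particles with spin and the Gaudin--Yang model.
\end{enumerate}

\begin{theorem}\label{th1}
Let the channel $\sigma$ be resonant. Then for every $N\ge2$, $f\in\HS$, $t_0>0$ and every bounded interval $I\subset\R$,
\begin{gather}
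\lim_{\eps\to0}\int_I\big\|(\A\e^\mu-\ii)^{-1}Jf-J(\A^\mu-\ii)^{-1}f\big\|^2\d\mu=0,\label{main1}\\
\lim_{\eps\to0}\int_I\sup_{|t|\le t_0}\big\|e^{-\ii t\A\e^\mu}Jf-Je^{-\ii t\A^\mu}f\big\|^2\d\mu=0.\label{main2}
\end{gather}
\end{theorem}

We say that $\A\e^{\mu\e}$ \emph{converges strongly} to $\A$ if $(\A\e^{\mu\e}-\ii)^{-1}Jf\to J(\A-\ii)^{-1}f$ for all $f\in\HS$. The unitary groups then converge in the same sense, locally uniformly in time (see Subsection~\ref{sub42}).

\begin{corollary}\label{cor}
{\rm(a)} Let the channel $\sigma$ be resonant. For each $\mu\in\R$ there are $\mu\e\to\mu$, independent of $N$, such that $\A\e^{\mu\e}$ converges strongly to $\A^\mu$ for every $N$.

{\rm(b)} For every $W$ as above there is $\lambda>0$ with the following property. For each $\beta\in(\R\setminus\{0\})\cup\{\infty\}$ there are $\lambda\e\to\lambda$ such that, for every $N$, the Hamiltonian of $N$ spinless fermions with the pair potential $-\lambda\e\eps^{-2}W(x/\eps)$ converges strongly to the $\delta'$-gas of strength $\beta$.
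\end{corollary}

\begin{theorem}\label{th2}
Let the channel $\sigma$ be non-resonant, and let $\mu\e\in\R$ be bounded. Then $\A\e^{\mu\e}$ converges strongly to $\A^\infty$ for every $N$.
\end{theorem}

If $V$ binds clusters, the lowest energies tend to $-\infty$, so convergence of eigenvalues requires a lower bound. It turns out that a lower bound at one smaller detuning is enough.

\begin{theorem}\label{th3}
In situation {\rm(I)}, let the channel $\sigma$ be resonant and let $U_0\to\infty$ at infinity. Fix $N$, and suppose that for some $\mu_0$ and $C$
\begin{equation}\label{stab}
L\e+\mu_0W\e\ge-C\quad\text{for all small }\eps.
\end{equation}
If $\mu\e\to\mu\in(\mu_0,\infty)$, then
\[
\big\|(\A\e^{\mu\e}-\ii)^{-1}-J(\A^\mu-\ii)^{-1}J^*\big\|\to0 .
\]
Moreover, for each $k$ the $k$-th eigenvalue of $\A\e^{\mu\e}$, counted with multiplicity, converges to that of $\A^\mu$.
\end{theorem}

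Subsection~\ref{sub45} gives a fermionic example in which \eqref{stab} holds for every $\mu_0$.

\begin{remark}
We do not decide whether the averaging in Theorem~\ref{th1} can be dropped for every $V$. We also obtain no rate and no uniformity in $N$.
\end{remark}

\section{Few-body framework}\label{sec3}

In this section all functions are $\sigma$-symmetric, and $\mathbf T$ is the sum of the operators $T_j$ for the particles involved. The positive constants $C,c_0,\kappa$ may change from line to line.

\subsection{Two particles}

\begin{lemma}\label{two}
The spectral subspace of $h$ for $(-\infty,0]$ has finite dimension. Its elements, and the functions $\phi-\iota_\sigma$ from \eqref{res}, decay exponentially as $|r|\to\infty$, together with their $r$-derivatives. Moreover:

{\rm(a)} If the channel $\sigma$ is resonant and $\phi_*$ is a minimizer in \eqref{gamma}, then the equation $h\phi_1=-W\phi_*$ has a solution $\phi_1=(\frac\gamma2|r|+\mathrm{const})\iota_\sigma+O(e^{-\kappa|r|})$.

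{\rm(b)} If it is not resonant, then $h\phi_1=0$ has a solution $\phi_1=(|r|+\mathrm{const})\iota_\sigma+O(e^{-\kappa|r|})$.

These expansions at infinity may be differentiated in $r$.
\end{lemma}

\begin{proof}
Let $\D$ be the Hilbert space of functions with finite squared norm
\begin{equation}\label{dform}
\dd[u]=\int_\R\big(\|u'\|^2+\|\mathbf T^{1/2}u\|^2\big)\d r+\int_{|r|<r_0}\|u\|^2\d r.
\end{equation}
By Hardy's inequality, compactly supported functions are dense in $\D$. By Rellich's theorem, the form of $h$ differs from $\dd$ by a compact form. It is therefore positive definite on a subspace of finite codimension, and the Fredholm alternative holds for it. This proves the first assertion.

For $|r|>r_0$ the variables separate, which gives all the decay statements. In particular, every null vector $u\in\D$ equals $c_u\iota_\sigma+O(e^{-\kappa|r|})$ for some constant $c_u$.

Let $\psi$ be $|r|\iota_\sigma$ times an even cut-off function which vanishes for $|r|\le r_0$ and equals $1$ near infinity. Then $h\psi$ has compact support, and $(h\psi,u)=-2\overline{c_u}$ for every null vector $u$. In case (b) all $c_u$ vanish, so $hv=-h\psi$ has a solution $v\in\D$. We put $\phi_1=\psi+v$.

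In case (a), minimality gives $(W\phi_*,u)=0$ for null vectors with $c_u=0$. Hence $W\phi_*+\frac\gamma2h\psi$ is orthogonal to all null vectors. We solve $hv=-W\phi_*-\frac\gamma2h\psi$ in $\D$ and put $\phi_1=\frac\gamma2\psi+v$.
\end{proof}

\subsection{Three particles}\label{sub32}

Assume that the channel $\sigma$ is resonant. Let $y\in\R^2$ be Euclidean coordinates in the plane $z_1+z_2+z_3=0$. The relative three-body operator is
\[
H=-\Delta_y+\mathbf T+\sum_{i<j}V(\tilde x_j-\tilde x_i,z_j-z_i).
\]
The collision lines form six rays. Let $\Sigma$ be their $r_0$-neighbourhood, and let $B_\rho=\{|y|<\rho\}$. We divide the plane into six cones $|r|<s/\sqrt3$, where $s$ is the coordinate along a ray and $r$ the coordinate across it. Thus $s$ is a function on the whole plane, and its level sets are hexagons. Fix a large $R$. For $s>R-1$ one has, in each cone,
\[
H=-\partial_s^2+\h,\qquad \h=h+T_3,
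\]
after relabelling the particles.

Let $\Phi_\infty=J1$ be $\chi^{\otimes3}$ with the sign factor of Section~\ref{sec2}. Choose the solution of \eqref{res} that is orthogonal to the $L^2$-kernel of $h$. It is then orthogonal to all eigenfunctions with non-positive eigenvalues. In each cone we write $\phi$ for its product with $\pm\chi(\tilde x_3)$, taking the sign for which $\phi-\Phi_\infty$ decays in $r$. Let $\zeta$ be smooth and even, with $\zeta=1$ on $[-\frac14,\frac14]$ and support in $[-\frac12,\frac12]$. Define $\Phi$ as $\Phi_\infty+\zeta(r/s)(\phi-\Phi_\infty)$, cut off radially near the origin. Then $H\Phi$ decays exponentially.

\emph{The dimer channels.} By Lemma~\ref{two}, the spectral subspace of $\h$ for $(-\infty,0]$ has a finite orthonormal basis of exponentially decaying eigenfunctions. The rays form two orbits under permutations, and we list this basis once for each orbit:
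\[
\h\eta_m=-k_m^2\eta_m,\qquad k_m\ge0,\qquad m=1,\dots,m_0.
\]
For each orbit, orthonormalize the functions $\zeta(r/s)\eta_m$ by the Gram--Schmidt procedure. Extend them by symmetry to the three cones of the orbit, and divide by $\sqrt3$. This gives orthonormal functions $e_m(s,\cdot)$ on each hexagon with $s>R-1$. For a $\C^{m_0}$-valued function $d(s)$ put
\[
Ed=\sum_md_m(s)e_m,\qquad (E^*v)_m(s)=\big(v(s,\cdot),e_m(s,\cdot)\big),\qquad k=\mathrm{diag}(k_m).
\]
Then $E^*Ed=d$. With norms taken on the hexagons, we have
\begin{align}
HEd&=E(-d''-k^2d)+O\big(e^{-\kappa s}(|d|+|d'|)\big),\label{HE}\\
E^*Hv&=-(E^*v)''-k^2E^*v+O\big(e^{-\kappa s}(\|v\|+\|\partial_sv\|)\big).\label{EH}
\end{align}
Choose $s_0\in(R-1,R)$ with $k_m(R-s_0)<\pi/2$ for all $m$. Let $\vartheta(s)$ be smooth, vanish on a neighbourhood of $(-\infty,s_0]$, and equal $1$ for $s\ge R$.

\begin{proposition}\label{three}
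There are a solution $w$ of $Hw=0$ and, for small $\eps$, numbers $M\e\ne0$ such that
\begin{equation}\label{split}
M\e^{-1}w(y/\eps)=w\e(y)+\sum_{k_m>0}a_{m,\eps}\big(\vartheta e^{\ii k_ms}e_m\big)(y/\eps),
\end{equation}
where, as $\eps\to0$,
\begin{gather}
a_{m,\eps}\to0,\qquad w\e\to\Phi_\infty\ \text{ and }\ y\cdot\nabla w\e\to0\ \text{ in }L^2(B_1),\label{w1}\\
\limsup\ \eps^{-1}\|w\e\|^2_{L^2(B_\delta\cap\eps\Sigma)}\le C\delta\qquad(0<\delta<1).\label{w2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: an inequality across a cone.} Let $\Lambda=1+\sum k_m^2$. Denote by $\dd_s$ and $\h_s$ the form \eqref{dform} and the form of $\h$, with integration restricted to $|r|<s/\sqrt3$. In a fixed cone put
\[
q_s[u]=\h_s[u]+3\Lambda\sum_m|(u,e_m(s,\cdot))|^2,\qquad
\ell(u)=\frac{\int_{|r|<r_0+1}(u,\phi)\d r}{\int_{|r|<r_0+1}\|\phi\|^2\d r},
\]
and $u^\flat=u-\ell(u)\phi$. We claim that if $R$ is large, then for $s\ge R$
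\begin{equation}\label{coer}
c_0\dd_s[u^\flat]-Ce^{-\kappa s}|\ell(u)|^2\le q_s[u]\le C\dd_s[u^\flat]+Ce^{-\kappa s}|\ell(u)|^2.
\end{equation}
Note that $\|u(r)\|^2\le C(1+|r|)\dd_s[u]$. Integration by parts and the relations $\phi\perp\eta_m$ give $|q_s[\phi,u]|\le Ce^{-\kappa s}\dd_s[u]^{1/2}$. Thus it suffices to treat the case $\ell(u)=0$, in which the upper bound is clear.

Suppose the lower bound fails. Then there are $s_j\to\infty$ and $u_j$ with $\ell(u_j)=0$, $\dd_{s_j}[u_j]=1$ and $\limsup q_{s_j}[u_j]\le0$. Pass to a local weak limit $u$; it has $\dd[u]\le1$. The terms of $q_{s_j}-\dd_{s_j}$ converge, by compactness and exponential decay. Hence $u\ne0$ and $q_\infty[u]\le0$, where $q_\infty$ is the form of $\h+\Lambda P$ and $P$ is the spectral projection of $\h$ for $(-\infty,0]$.

By density, $q_\infty$ is non-negative on functions of finite $\dd$-norm. Therefore $(\h+\Lambda P)u=0$. Pairing with the $\eta_m$ gives $Pu=0$, and so $\h u=0$. By separation of variables, $u$ is a multiple of $\phi$ plus an $L^2$-solution. The latter vanishes because $Pu=0$. Now $\ell(u)=0$ forces $u=0$, a contradiction.

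\emph{Step 2: the energy space.} Let $\E$ be the completion of the compactly supported functions in the form domain of $H$ with respect to
\[
\|v\|_\E^2=\int_{s<R}\big(\|\nabla v\|^2+\|\mathbf T^{1/2}v\|^2+\|v\|^2\big)\d y+\sum_{\rm cones}\int_R^\infty\big(\|\partial_sv(s,\cdot)\|^2+\dd_s[v(s,\cdot)^\flat]\big)\d s.
\]
Let $\mathcal W$ be one of the six open wedges outside $\Sigma$, and put $v_0(y)=(v(y),\Phi_\infty(y))_{L^2(S^3)}$. The corresponding component of $\phi$ equals $1$ for $|r|\ge r_0$. Hence
\[
\|\nabla v_0\|_{L^2(\mathcal W)}^2+\int_R^\infty|v_0(s,\pm r_0)-\ell(v(s,\cdot))|^2\d s\le C\|v\|^2_\E.
\]
For large $\rho$, let $M_\rho(v)$ be the mean of $v_0$ over the sector of $\mathcal W$ of radius $\rho$. The scaled Poincar\'e and trace inequalities give $|M_{2\rho}(v)-M_\rho(v)|\le C\|v\|_\E$, so that $|M_\rho(v)|\le C\log\rho\,\|v\|_\E$. They also give
\[
\rho^{-2}\|v_0-M_\rho(v)\|^2_{L^2(\mathcal W\cap B_\rho)}+\rho^{-1}\int_R^\rho|\ell(v(s,\cdot))-M_\rho(v)|^2\d s\le C\|v\|_\E^2.
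\]
In the cones we write
\[
v_\rho:=v-M_\rho(v)\Phi=v^\flat+\big(\ell(v)-M_\rho(v)\big)\phi+M_\rho(v)(\phi-\Phi).
\]
The norm of $\E$ controls in $L^2$ the derivatives $\partial_sv$ and $\partial_rv^\flat$, the restriction of $v^\flat$ to $\Sigma$, and the component of $v^\flat$ orthogonal to $\chi^{\otimes3}$. The last control comes from the spectral gap of $\mathbf T$. Altogether,
\begin{equation}\label{scale}
\rho^{-2}\|v_\rho\|^2_{L^2(B_\rho)}+\rho^{-2}\|y\cdot\nabla v_\rho\|^2_{L^2(B_\rho)}+\rho^{-1}\|v_\rho\|^2_{L^2(B_\rho\cap\Sigma)}\le C\|v\|_\E^2 .
\end{equation}
For compactly supported $v$, both $M_\rho(v)$ and the left-hand side of \eqref{scale} tend to zero as $\rho\to\infty$. By density, for every $v\in\E$
\begin{equation}\label{small}
\text{the left-hand side of \eqref{scale} tends to }0,\qquad M_\rho(v)=o(\log\rho).
\end{equation}

Put $\langle y\rangle=1+|y|$, $\F=\langle y\rangle^{-5/4}L^2$ and $\F'=\langle y\rangle^{5/4}L^2$. By the above bounds, $\E$ is continuously embedded in $\F'$. In view of \eqref{coer}, for large $K$ the form
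\[
q[v]=H[v]+\Lambda\|E^*v\|^2_{L^2(R,\infty)}+K\|\langle y\rangle^{-2}v\|^2
\]
is equivalent to $\|v\|_\E^2$. Here $H[\cdot]$ is the form of $H$.

\emph{Step 3: an injective parametrix.} For $f\in\F$ let $v\in\E$ solve $q[v,\cdot]=(f,\cdot)$. With $c=\mathbf 1_{s>R}E^*v$, this means
\[
Hv+\Lambda Ec+K\langle y\rangle^{-4}v=f.
\]
We have $c\in H^1(R,\infty)$. By \eqref{EH}, $-c''+(\Lambda-k^2)c$ lies in $s^{-5/4}L^2(R,\infty)$. Since $\Lambda-k^2\ge1$, the Green function of this equation decays exponentially. Hence $\|s^{5/4}c\|_{L^2}\le C\|f\|_\F$.

We compensate the artificial term $\Lambda Ec$ by outgoing waves. For $s>s_0$ put
\[
d(s)=\Lambda\int_R^\infty\frac{\sin k(\min\{s,s'\}-s_0)}{k}\,e^{\ii k(\max\{s,s'\}-s_0)}c(s')\d s',
\]
with the obvious limit when $k_m=0$. Then $-d''-k^2d=\Lambda c$ and $d(s_0)=0$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{das}
d=O(s^{1/4}),\qquad d'-\ii kd=O(s^{-3/4}),\qquad d_m=a_me^{\ii k_ms}+o(1)\ \text{ if }k_m>0 .
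\end{equation}
Define $Qf=v+E(\vartheta d)\in\F'$. By \eqref{HE}, $HQf=f+\mathcal Cf$, where
\[
\mathcal Cf=-K\langle y\rangle^{-4}v-E(\vartheta''d+2\vartheta'd')+O\big(e^{-\kappa s}(|d|+|d'|)\big).
\]
By Rellich's theorem and the decay of the weights, $\mathcal C$ is a compact operator in $\F$.

The map $Q$ is injective. Indeed, if $Qf=0$, then $c=-d$ for $s>R$. There $d$ is a square integrable solution of $d''=(\Lambda-k^2)d$, so $d_m'(R)=-(\Lambda-k_m^2)^{1/2}d_m(R)$. On $(s_0,R)$ the function $d_m$ is a multiple of $k_m^{-1}\sin k_m(s-s_0)$, whose logarithmic derivative at $R$ is positive. Hence $d=0$, and then $v=0$ and $f=0$.

We also need Green's identity. For $w=Qf$ and $\tilde w=Q\tilde f$,
\begin{equation}\label{green}
(Hw,\tilde w)-(w,H\tilde w)=-2\ii\sum_{k_m>0}k_ma_m\overline{\tilde a_m}.
\end{equation}
To prove it, note that $v$ and $E(\vartheta d)$ lie in $\F'$ and are mapped by $H$ into $\F$. The pair $v,\tilde v$ contributes zero, because $q$ is Hermitian. In each remaining pair, cut off a factor of the form $E(\vartheta d)$ between $s=\rho$ and $s=\rho+1$, and integrate by parts. For the mixed pairs the commutator term tends to zero, by \eqref{das} and the bound on $s^{5/4}c$. For the last pair it is, up to $o(1)$, an average over $[\rho,\rho+1]$ of $(d,\tilde d')_{\C^{m_0}}-(d',\tilde d)_{\C^{m_0}}$. By \eqref{das} this tends to the right-hand side of \eqref{green}.

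\emph{Step 4: an alternative.} Put $\Phi_1=\Phi\log|y|$. Then
\[
H\Phi_1=\log|y|\,H\Phi-2|y|^{-2}y\cdot\nabla\Phi
\]
has norm $O(s^{-2})$ on the hexagons, so it belongs to $\F$.

If $H\Phi_1\in\ran(1+\mathcal C)$, there is a solution $w=\Phi_1+Qf$ of $Hw=0$. In this case we set $B=1$.

Otherwise we set $B=0$ and consider the space of solutions $\mathcal Z=Q\ker(1+\mathcal C)$. Since $Q$ is injective and $1+\mathcal C$ has index zero, $\dim\mathcal Z$ equals the codimension of $\ran(1+\mathcal C)$. For $w\in\mathcal Z$, identity \eqref{green} with $\tilde w=w$ shows that
\begin{equation}\label{nowaves}
a_m=0\quad\text{whenever }k_m>0.
\end{equation}
The same identity with general $\tilde w$ then shows that $w$ annihilates $\ran(1+\mathcal C)$. Thus $\mathcal Z$ is the whole annihilator of this closed subspace. We can therefore choose $w\in\mathcal Z$ with
\begin{equation}\label{nonzero}
(w,H\Phi_1)\ne0.
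\end{equation}

\emph{Step 5: asymptotics.} In both cases $Hw=0$, and $E^*w=BE^*\Phi_1+c+d$ for $s>R$. By \eqref{EH}, $E^*w$ differs from a solution of $u''+k^2u=0$ by an exponentially decaying function. Since $\phi\perp\eta_m$ and $\log|y|=\log s+O(r^2/s^2)$, we have $E^*\Phi_1\in H^1(R,\infty)$. The second relation in \eqref{das} excludes the terms $e^{-\ii k_ms}$ for $k_m>0$, and the linear term for $k_m=0$. Hence there are constants $a_m$, now for all $m$, with $d_m-a_me^{\ii k_ms}\in H^1(s_0,\infty)$. The map $d\mapsto E(\vartheta d)$ takes $H^1$ into $\E$. So, with a new $v\in\E$,
\begin{equation}\label{normal}
w=B\Phi_1+v+\sum_ma_m\vartheta e^{\ii k_ms}e_m.
\end{equation}

Put $M(\rho)=B\log\rho+M_\rho(v)$. If $B=1$, then $|M(\rho)|\to\infty$ by \eqref{small}. We claim that $\liminf|M(\rho)|>0$ if $B=0$.

Suppose instead that $M(\rho)\to0$ along a sequence. Along it, $\|w\|_{L^2(B_\rho)}=o(\rho)$ by \eqref{small}. Let $\theta\in C_0^\infty(B_1)$ be radial and equal to $1$ on $B_{1/2}$, and put $\theta_\rho=\theta(\cdot/\rho)$. The commutator $[H,\theta_\rho]$, applied to $\Phi$ or to $\Phi\log(|y|/\rho)$, has $L^2$-norm $O(\rho^{-1})$. Since $Hw=0$, along the sequence
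\[
(w,\theta_\rho H\Phi)\to0,\qquad (w,\theta_\rho H\Phi_1)-\log\rho\,(w,\theta_\rho H\Phi)\to0 .
\]
The first relation gives $(w,H\Phi)=0$, so $(w,\theta_\rho H\Phi)$ is exponentially small. The second then contradicts \eqref{nonzero}. This proves the claim.

Finally, set $M\e=M(1/\eps)$ and $a_{m,\eps}=a_m/M\e$. For $k_m>0$ these amplitudes tend to zero if $B=1$, and they vanish by \eqref{nowaves} if $B=0$. By \eqref{normal}, the decomposition \eqref{split} holds with
\[
w\e(y)=\Big(1+\frac{B\log|y|}{M\e}\Big)\Phi(y/\eps)+\frac{v_{1/\eps}(y/\eps)}{M\e}+\sum_{k_m=0}\frac{a_m}{M\e}(\vartheta e_m)(y/\eps).
\]
Here $1/M\e$ is bounded and $B/M\e\to0$. The first and last terms are explicit, and the middle term is controlled by \eqref{small}. This yields \eqref{w1} and \eqref{w2}.
\end{proof}

\subsection{Distributions supported on a subspace}

We shall use the following standard fact.

\begin{lemma}\label{distr}
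Let $\Xi\in H^{-2}\loc$ be a distribution of $(y,z')\in\R^d\times\R^{N-d}$, defined on an open set and supported in $\{y=0\}$. If $d\ge4$, then $\Xi=0$. If $d\in\{2,3\}$, then locally $\Xi=\delta(y)\otimes b(z')$ for some distribution $b$.
\end{lemma}

\begin{proof}
After multiplying $\Xi$ by a cut-off function, its Fourier transform is a polynomial in the variable $\xi$ dual to $y$. For almost every value of the other variable, this polynomial is square integrable with the weight $(1+|\xi|^2)^{-2}$. If it is not zero, its degree $j$ therefore satisfies $2j+d<4$.
\end{proof}

\section{Proofs of the main results}\label{sec4}

\subsection{Identification of weak limits}

We call an intersection of collision hyperplanes a \emph{flat}. A point of a flat is \emph{generic} if it lies on no smaller flat.

\begin{proposition}\label{ident}
Let the channel $\sigma$ be resonant. Let $\eps\to0$ along a sequence, and let $\mu\e\to\mu\in\C$. Let $(L\e+\mu\e W\e)u\e=F\e$, where $u\e$ is $\sigma$-symmetric in situation {\rm(I)}. Suppose that
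\[
u\e,\quad F\e,\quad W\e^{1/2}u\e\quad\text{are bounded in }L^2\loc,
\]
and that $J^*u\e\rightharpoonup u$ and $J^*F\e\rightharpoonup F$ in $L^2\loc(\R^N)$. Then $u\in H^1\loc(\R^N)$ and
\[
-\Delta u+\mu\gamma\,u\,\delta_\Gamma=F.
\]
\end{proposition}

\begin{proof}
For compactly supported $\psi\e$ in the domain of $L\e$ we have
\begin{equation}\label{test}
(F\e,\psi\e)-(u\e,L\e\psi\e)=\mu\e(W\e u\e,\psi\e).
\end{equation}
The choice $\psi\e=J\psi$ shows that $-\Delta u=F$ off $\Gamma$. Write $G(\psi)=(F,\psi)+(u,\Delta\psi)$, where $\Delta\psi$ is computed off $\Gamma$. In the test functions below we omit the factors $\chi$ of the particles that do not collide, as well as a locally constant sign.

\emph{Step 1: one pair.} Let $(r,z')$ be orthonormal coordinates in which a collision hyperplane is $\{r=0\}$. Let $g(z')$ be real and smooth, with compact support consisting of generic points. Let $\theta(r)$ be an even cut-off function with small support, equal to $1$ near $0$. The function $u_g(r)=\int u(r,z')g(z')\d z'$ is of class $H^2$ on each side of $0$. Integration by parts gives
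\begin{gather*}
G(r\theta g)=u_g(-0)-u_g(+0),\qquad G(|r|\theta g)=-u_g(-0)-u_g(+0),\\
G(\theta g)=u_g'(+0)-u_g'(-0).
\end{gather*}

In situation (I) the function $u_g$ is even. In situation (II), take $\phi_1$ from Lemma~\ref{two}(b) for the channel $-\sigma$, and put $\psi\e=\eps\phi_1(r/\eps)\theta g$. Since $|r|\iota_{-\sigma}=r\iota_\sigma$, we have in $L^2$
\begin{equation}\label{nonres}
\psi\e\to J(r\theta g),\qquad L\e\psi\e\to-J\Delta(r\theta g),\qquad W\e\psi\e\to0.
\end{equation}
Hence $G(r\theta g)=0$. In both situations, therefore, $u_g$ is continuous at $0$.

Now take $\phi_*$ and $\phi_1$ from Lemma~\ref{two}(a), and put $\psi\e=\phi_*(r/\eps)\theta g$ and $\psi\e^1=\eps\phi_1(r/\eps)\theta g$. In $L^2$,
\begin{gather*}
\psi\e\to J(\theta g),\qquad L\e\psi\e\to-J\Delta(\theta g),\qquad W\e\psi\e^1\to0,\\
\psi\e^1\to\tfrac\gamma2J(|r|\theta g),\qquad L\e\psi\e^1+W\e\psi\e\to-\tfrac\gamma2J\Delta(|r|\theta g).
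\end{gather*}
Inserting first $\psi\e^1$ and then $\psi\e$ into \eqref{test}, we obtain
\begin{equation}\label{jump}
\lim\,(W\e u\e,\psi\e)=\gamma u_g(0),\qquad u_g'(+0)-u_g'(-0)=\mu\gamma u_g(0).
\end{equation}
For small $\eps$ one has $\|W\e^{1/2}\psi\e\|^2=\gamma\|g\|^2$. So the first relation also gives
\begin{equation}\label{trace}
\sqrt\gamma\,|u_g(0)|\le\|g\|\,\liminf\|W\e^{1/2}u\e\|_{L^2(\operatorname{supp}\theta g)} .
\end{equation}
Thus the trace of $u$ is square integrable on every bounded part of $\Gamma$, up to the smaller flats. Consequently $u\delta_\Gamma\in H^{-1}\loc$, and
\[
\Xi:=F+\Delta u-\mu\gamma\,u\delta_\Gamma\in H^{-2}\loc(\R^N).
\]
By \eqref{jump}, $\Xi$ is supported in the flats of codimension at least two.

\emph{Step 2: codimension two.} Near a generic point of such a flat, $\Xi=\delta(y)\otimes b(z')$ by Lemma~\ref{distr}. Let $\psi=\theta(y/\delta)g(z')$. Here $\theta\in C_0^\infty(B_1)$ is radial and equals $1$ on $B_{1/2}$, $g$ is a real test function supported near the point, and $\delta$ is small. Then
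\[
b(g)=G(\psi)-\mu\gamma\int_\Gamma u\psi\d\delta_\Gamma,
\]
and the integral tends to zero with $\delta$. To prove $b=0$ it suffices to show that
\begin{equation}\label{goal}
|G(\psi)|\le C\sqrt\delta.
\end{equation}

Suppose first that the flat describes two disjoint pairs, so $y=(r_1,r_2)$. Take $\psi\e=\psi\,\phi_*(r_1/\eps)\otimes\phi_*(r_2/\eps)$. Since $\partial_{r_j}\psi=O(r_j)$, we have $\psi\e\to J\psi$ and $L\e\psi\e\to-J\Delta\psi$ in $L^2$. Also $\limsup\|W\e^{1/2}\psi\e\|^2\le C\delta$. Now \eqref{test} gives \eqref{goal}.

Otherwise the flat describes a triple collision. Take $\psi\e=M\e^{-1}\psi\,w(y/\eps)$ with $w$ from Proposition~\ref{three}. By \eqref{w1} and \eqref{w2}, again $\psi\e\to J\psi$ and $\limsup\|W\e^{1/2}\psi\e\|^2\le C\delta$. Recall that $Hw=0$ and that $\nabla_y\psi$ is a bounded multiple of $y$. Hence $L\e\psi\e$ equals $-J\Delta\psi+o(1)$ in $L^2$, plus finitely many terms $a_{m,\eps}X\e$ with
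\[
X\e=\eps^{-1}\psi_0(s,z')\,e^{\ii k_ms/\eps}\eta_m(r/\eps)\,\zeta_0(r),\qquad k_m>0.
\]
Here $\psi_0$ is a constant multiple of $\partial_s\psi|_{r=0}$, supported in $\delta/2\le s\le\delta$. The cut-off function $\zeta_0$ equals $1$ near $0$ and has small support. Since $a_{m,\eps}\to0$, \eqref{goal} will follow from \eqref{test} once we show that $(u\e,X\e)$ is bounded for fixed $\delta$.

By unique continuation, $W$ is positive definite on the finite-dimensional space $\ker(\h+k_m^2)$. So this space contains a function $\tilde\eta$ such that $\eta_m-W\tilde\eta$ is orthogonal to the whole space. The eigenvalue $-k_m^2$ is isolated, and we can solve
\[
(\h+k_m^2)\xi=\eta_m-W\tilde\eta.
\]
Separation of variables for $|r|>r_0$ shows that $\xi$ decays exponentially. Put
\[
\xi\e=\eps\psi_0e^{\ii k_ms/\eps}\xi(r/\eps)\zeta_0,\qquad \tilde\eta\e=\psi_0e^{\ii k_ms/\eps}\tilde\eta(r/\eps)\zeta_0.
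\]
Then $\xi\e$, $W\e\xi\e$ and $L\e\xi\e-X\e+W\e\tilde\eta\e$ are all $O(\sqrt\eps)$ in $L^2$. Inserting $\xi\e$ into \eqref{test} gives
\[
(u\e,X\e)=(W\e^{1/2}u\e,W\e^{1/2}\tilde\eta\e)+o(1)=O(1),
\]
as required.

\emph{Step 3: higher codimension.} Now $\Xi$ is supported in the flats of codimension at least three. Off these flats $\Delta u\in H^{-1}\loc$, so $u\in H^1\loc$ there. Its Sobolev trace is the trace found in Step 1.

Near a generic point of a flat of codimension three, $\Xi=\delta(y)\otimes b(z')$ with $y\in\R^3$. Integrate the equation against a test function $g(z')$. We find that
\[
\int u(y,z')g(z')\d z'+\frac{b(g)}{4\pi|y|}
\]
is of class $H^1$ near $y=0$. Restrict this function to a collision plane through $y=0$. The restriction is square integrable near $0$, and so is the restriction of the first term, by \eqref{trace}. But $|y|^{-1}$ is not square integrable near the origin of a plane. Hence $b=0$.

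Lemma~\ref{distr} removes the remaining flats, in order of increasing codimension. Thus $\Xi=0$ and $u\in H^1\loc(\R^N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{cor}}\label{sub42}

For $\im\mu\le0$ the operators $\A\e^\mu$ and $\A^\mu$ are associated with closed sectorial forms. Their numerical ranges lie in the closed lower half-plane. Therefore
\[
u\e(\mu)=(\A\e^\mu-\ii)^{-1}Jf,\qquad u(\mu)=(\A^\mu-\ii)^{-1}f
\]
are holomorphic for $\im\mu<0$, continuous up to the real axis, and bounded by $\|f\|$. Taking imaginary parts in the equation gives
\begin{equation}\label{apriori}
\|u\e(\mu)\|^2+|\im\mu|\,\|W\e^{1/2}u\e(\mu)\|^2=\im\,(u\e(\mu),Jf)\le\|f\|^2.
\end{equation}

Fix $\mu$ with $\im\mu<0$. By \eqref{apriori}, Proposition~\ref{ident} applies with $F\e=Jf+(\ii-U)u\e$. So every weak limit point $u$ of $J^*u\e(\mu)$ lies in $L^2\cap H^1\loc$ and solves
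\[
-\Delta u+\mu\gamma\,u\delta_\Gamma+(U-\ii)u=f.
\]
Test this equation with $\theta(z/\rho)^2u$, where $\theta$ is a cut-off function, and take real parts. The surface term is infinitesimally bounded with respect to the Dirichlet integral. Hence $\theta(\cdot/\rho)u$ stays bounded in the form domain as $\rho\to\infty$. Thus $u$ belongs to the form domain, and $u=u(\mu)$.

We have shown that $(u\e(\mu),Jg)\to(u(\mu),g)$ for $\im\mu<0$ and $g\in\HS$. These functions of $\mu$ are the Poisson integrals of their uniformly bounded boundary values. A bounded function is determined by its Poisson integral. Therefore the boundary values converge weak-$*$ in $L^\infty(\R)$, and $J^*u\e\rightharpoonup u$ in $L^2(I;\HS)$. By \eqref{apriori} for real $\mu$,
\[
\int_I\|u\e\|^2\d\mu=\int_I\im\,(u\e,Jf)\d\mu\ \longrightarrow\ \int_I\im\,(u,f)\d\mu=\int_I\|u\|^2\d\mu.
\]
Expanding $\|u\e-Ju\|^2$ now proves \eqref{main1}.

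Next we recall why strong convergence of $\A\e:=\A\e^{\mu\e}$ to $\A$ implies convergence of the groups. The operators are real, so the resolvents converge also at $-\ii$. By the Stone--Weierstrass theorem, $g(\A\e)Jf\to Jg(\A)f$ for $g\in C_0(\R)$, uniformly on compact subsets of $C_0(\R)$. We apply this to the functions $e^{-\ii t\lambda}g(\lambda)$, $|t|\le t_0$, and use the density of the vectors $g(\A)f$.

By \eqref{main1} and separability, every sequence $\eps\to0$ has a subsequence along which $\A\e^\mu$ converges strongly to $\A^\mu$ for almost every $\mu\in I$. Dominated convergence now gives \eqref{main2}. Theorem~\ref{th1} is proved.

\medskip
For Corollary~\ref{cor}(a), choose a sequence of unit vectors $f_j$ containing a total subset of $\HS$ for every $N$. Put
\[
D\e(\mu')=\sum_j2^{-j}\big\|(\A\e^{\mu'}-\ii)^{-1}Jf_j-J(\A^{\mu'}-\ii)^{-1}f_j\big\|^2.
\]
By \eqref{main1}, the integral of $D\e$ over $(\mu-1,\mu+1)$ tends to zero. So does its mean over $(\mu-\delta\e,\mu+\delta\e)$, if $\delta\e\to0$ slowly enough. Choose $\mu\e$ in this interval so that $D\e(\mu\e)$ does not exceed the mean. The claim follows, because $(\A^{\mu'}-\ii)^{-1}$ is continuous in $\mu'$.

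For part (b) it remains to find $\lambda>0$ such that the channel $\sigma=-$ is resonant for $V=-\lambda W$. Then $\lambda\e=\lambda-\eps\mu\e$ has the required property.

For $\sigma=-$, the component of $u\in\D$ along $\chi\otimes\chi$ is odd in $r$. Hence the first integral $\dd_0[u]$ in \eqref{dform} is equivalent to $\dd[u]$. The form of $W$ is compact, so $\D$ has a $\dd_0$-orthonormal basis $u_j$ with $(Wu_j,\cdot)=\nu_j\dd_0[u_j,\cdot]$ and $\nu_j\ge0$. If $\nu_j=0$, then $Wu_j=0$. If $\nu_j>0$, then $u_j$ is a null vector of $h$ for $V=-W/\nu_j$. Writing $u_j=c_j\iota_-+O(e^{-\kappa|r|})$ and integrating by parts, we get
\[
(Wu_j,\,r\chi\otimes\chi)=2\nu_jc_j.
\]
The functional $u\mapsto(Wu,r\chi\otimes\chi)$ does not vanish identically on $\D$. Hence $c_j\ne0$ for some $j$ with $\nu_j>0$, and we take $\lambda=1/\nu_j$. \qed

\subsection{Proof of Theorem~\ref{th2}}

Let $u\e=(\A\e^{\mu\e}-\ii)^{-1}Jf$. Let $u$ be a weak limit point of $J^*u\e$, and put $F=f+(\ii-U)u$. The test functions in \eqref{nonres} require no bound on $W\e^{1/2}u\e$. As before, $u_g$ is continuous at $0$. The same construction in the channel $\sigma$ gives $G(|r|\theta g)=0$. Hence both traces of $u$ vanish at generic points of the hyperplanes.

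Restrict $u$ and $F$ to one component of $\R^N\setminus\Gamma$, and extend them to antisymmetric functions $\tilde u$ and $\tilde F$. The distribution $\Xi=\tilde F+\Delta\tilde u$ is antisymmetric and is supported in the flats of codimension at least two. A distribution $\delta(y)\otimes b$ is invariant under a transposition that fixes its flat pointwise. Applying Lemma~\ref{distr} in order of increasing codimension, we therefore get $\Xi=0$.

So $\tilde u\in H^2\loc(\R^N)$. It follows that $u\in H^1\loc(\R^N)$ and that $u$ vanishes on $\Gamma$. The cut-off argument of Subsection~\ref{sub42} gives $u=(\A^\infty-\ii)^{-1}f$. Finally, $\|u\e\|^2=\im\,(u\e,Jf)\to\|u\|^2$, so $u\e\to Ju$. \qed

\subsection{Proof of Theorem~\ref{th3}}

We must exclude concentration near $\Gamma$ at all scales between $\eps$ and $1$. Put $d\e(z)=\max\{\eps,\dist(z,\Gamma)\}$ and $\omega(z)=(1+|z|)^{-p}$.

\begin{lemma}\label{conc}
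Let the channel $\sigma$ be resonant, and let $\mu$ range over a bounded subset of $\R$. Let $u$ be $\sigma$-symmetric and $F=(L\e+\mu W\e)u$. Then for $0<\eps\le\rho\le1$
\[
\|\omega u\|^2_{L^2(\{d\e\le\rho\})}\le C\rho\,\big(\|\omega u\|^2+\|\omega F\|^2+\|\omega W\e^{1/2}u\|^2\big).
\]
\end{lemma}

\begin{proof}
We first show that for each $\tau>0$ there is $C_\tau$ such that, for all $z^0\in\Gamma$ and $\eps\le\rho\le1$,
\begin{equation}\label{local}
\|u\|^2_{L^2(B(z^0,2\rho)\cap\{d\e>\rho/2\})}\le\tau\|u\|^2+C_\tau\big(\rho^4\|F\|^2+\rho\|W\e^{1/2}u\|^2\big),
\end{equation}
with the norms on the right taken over the ball $B(z^0,4\rho)$. Dilation replaces $(\eps,\mu)$ by $(\eps/\rho,\mu\rho)$, so we may take $\rho=1$.

Suppose \eqref{local} fails. Then there is a sequence of data for which $\|u\|=1$, $F\to0$ and $W\e^{1/2}u\to0$ on the balls of radius $4$, while the left-hand side is at least $\tau$. Translate the centres to the origin. After passing to a subsequence, $\eps$ and $\mu$ converge, and each hyperplane either converges or escapes to infinity. The limiting hyperplanes are distinct, and their union $\Gamma_\infty$ contains the origin.

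If $\lim\eps>0$, then Caccioppoli's inequality and Rellich's theorem give a subsequence converging in $L^2\loc(B(0,4))$. The limit solves a Schr\"odinger equation with a locally bounded potential on $B(0,4)\times S^N$. It vanishes on a non-empty open set, because $W$ is positive near $0$. By unique continuation it is zero, a contradiction.

If $\lim\eps=0$, the pair potentials eventually vanish on each compact subset of $B(0,4)\setminus\Gamma_\infty$. There Caccioppoli's inequality bounds $\nabla u$ and $\eps^{-1}\mathbf T^{1/2}u$. So a subsequence converges strongly on these sets to $\chi^{\otimes N}$ times a harmonic function. Each component of $B(0,4)\setminus\Gamma_\infty$ has a boundary point in $B(0,4)$ that lies on exactly one hyperplane. Step 1 in the proof of Proposition~\ref{ident} is local and applies near this point. By \eqref{trace} and \eqref{jump}, the limit of $J^*u$ has zero trace there, and its normal derivative has no jump. This limit is even across the hyperplane, so both its Cauchy data vanish. Hence it vanishes in the component. This is again a contradiction, and \eqref{local} is proved.

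Normalize the bracket in the statement of the lemma to be $1$. Let $A_j$ be the integral of $\|\omega u\|^2$ over $\{2^{-j-1}<d\e\le2^{-j}\}$. It vanishes when $2^{-j}<\eps$. Sum \eqref{local}, with $\rho=2^{-j}$ and weights $\omega(z^0)^2$, over a maximal $\rho$-separated subset of $\Gamma$. The balls have bounded overlap, and $\omega$ varies by a bounded factor on each. Therefore
\[
A_j\le C\tau\sum_{i\ge j-2}A_i+CC_\tau2^{-j},\qquad j\ge2.
\]
The finite number $X=\max_{j\ge0}2^jA_j$ thus satisfies $X\le2+8C\tau X+CC_\tau$. Choosing $\tau$ small bounds $X$, and summation over $j$ completes the proof.
\end{proof}

Now let $f\e$ be any $\sigma$-symmetric unit vectors, and put $u\e=(\A\e^{\mu\e}-\ii)^{-1}f\e$. By \eqref{stab},
\[
(\mu\e-\mu_0)\|W\e^{1/2}u\e\|^2+\|U^{1/2}u\e\|^2\le C.
\]
Pass to a subsequence with $J^*f\e\rightharpoonup f$. As in Subsection~\ref{sub42}, Proposition~\ref{ident} gives $J^*u\e\rightharpoonup u=(\A^\mu-\ii)^{-1}f$.

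On compact subsets of $\R^N\setminus\Gamma$ we have $u\e\to Ju$ strongly, by Caccioppoli's inequality. The mass of $u\e$ near infinity is uniformly small, because $U\to\infty$. Its mass near bounded parts of $\Gamma$ is uniformly small by Lemma~\ref{conc}, which applies since $\omega U$ is bounded. Hence $u\e\to Ju$ in $L^2$.

The resolvent of $\A^\mu$ is compact, so $J(\A^\mu-\ii)^{-1}J^*f\e\to Ju$ as well. Since the $f\e$ were arbitrary, the resolvents converge in norm. By the uniform lower bound, they converge in norm also at a real point below all the spectra. The min-max principle then gives the convergence of eigenvalues. \qed

\subsection{A stable example}\label{sub45}

Let $\sigma=-$, let $W$ be the indicator function of the slab $\R^{n-1}\times(-1,1)$, and let $V=-\frac{\pi^2}2W$. This channel is resonant: the resonance function equals $\sin(\frac\pi2(z_2-z_1))\,\chi\otimes\chi$ inside the well. Suppose that the positive eigenvalues of $T$ exceed $\pi^2N^2/4$. We verify \eqref{stab} for any $\mu_0\le0$.

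The subspace $\ran J$ is reducing. On its orthogonal complement the transversal energy dominates the potential for small $\eps$. On $\ran J$ the operator is unitarily equivalent to $\eps^{-2}H_N$, where
\[
H_N=-\Delta+\Big(\eps\mu_0-\frac{\pi^2}2\Big)\sum_{i<j}\mathbf 1_{\{z_j-z_i<1\}}
\]
in the region $z_1<\dots<z_N$, with Dirichlet conditions.

For small $\eps$, the equations $k\cot k=-\varkappa$ and $k^2+\varkappa^2=\pi^2/4-\eps\mu_0/2$ have a solution with $k$ near $\pi/2$ and $0\le\varkappa\le C\eps$. Put $\psi(t)=\sin kt$ for $0<t\le1$ and $\psi(t)=e^{-\varkappa(t-1)}\sin k$ for $t>1$. Then $g=\psi'/\psi\ge-\varkappa$. The Jastrow function $\Psi=\prod_{i<j}\psi(z_j-z_i)$ is positive and satisfies
\[
\frac{H_N\Psi}\Psi=-N(N-1)\varkappa^2+2\sum_{i<j<l}\Big[g(a)g(b)-g(a+b)\big(g(a)+g(b)\big)\Big],
\]
where $a=z_j-z_i$ and $b=z_l-z_j$. If $a+b<1$, the bracket equals $k^2$. Otherwise it equals $(g(a)+\varkappa)(g(b)+\varkappa)-\varkappa^2\ge-\varkappa^2$. The ground state representation gives $H_N\ge-C\varkappa^2\ge-C\eps^2$, which is \eqref{stab}.

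\end{document}
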